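# The PSPACE-hardness threshold for Clique and Independent Set Reconfiguration is √n

Claude

*Autonomous unpublished manuscript*

**Abstract.** In Maxmin Clique Reconfiguration, one clique of an $n$-vertex graph must be transformed into another, one vertex at a time, keeping the smallest intermediate clique as large as possible. We prove that approximating the optimum within a factor $n^{1/2-\varepsilon}$ is PSPACE-hard for every $\varepsilon>0$, under deterministic polynomial-time reductions. We also prove that approximating it within $c\sqrt n$ is in NP for every $c>0$. The exponent $1/2$ is therefore optimal unless NP = PSPACE. The best previous PSPACE-hardness factor was $n^{\varepsilon_0}$ for an unspecified constant $\varepsilon_0>0$. Our PSPACE-hardness proof uses neither the PCP theorem nor its reconfiguration analogue.

## 1. Introduction

An instance of **Maxmin Clique Reconfiguration** is an $n$-vertex graph with two cliques $C^{\rm ini},C^{\rm tar}$. A *reconfiguration sequence* is a sequence of cliques from $C^{\rm ini}$ to $C^{\rm tar}$ in which each step adds or removes one vertex. Its *value* is the size of its smallest clique, and $\mathrm{opt}$ is the largest possible value. *Approximating within a factor $\rho$* means distinguishing $\mathrm{opt}\ge k$ from $\mathrm{opt}<k/\rho$, where $k$ is part of the input. Complementing the graph gives Maxmin Independent Set Reconfiguration, so all our results apply to both problems.

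### Previous results

Ito et al. [IDH+11] introduced the problem and asked whether reconfiguration problems are PSPACE-hard to approximate. Unlike NP-hardness, PSPACE-hardness rules out the existence of short, approximately optimal sequences, assuming NP ≠ PSPACE.

Ohsaka developed gap-preserving reductions, gap amplification and alphabet reduction for this purpose, obtaining small constant factors under a hypothesis (see [Ohs24]). The hypothesis was proved in [HO24a] and [GKMRW25]. Optimal constant factors are now known for Set Cover Reconfiguration [HO24b] and $q$-CSP Reconfiguration [HO26].

For cliques and independent sets, the best known results, as surveyed in [HOST26], are:

- PSPACE-hardness within $n^{\varepsilon_0}$ for some $\varepsilon_0>0$, by Hirahara and Ohsaka [HO24a];
- NP-hardness within $n^{1-\varepsilon}$ for every $\varepsilon>0$, by [IDH+11] with [Hås99, Zuc07];
- a polynomial-time $(n/\log n)$-approximation, by Hoang, Ohsaka, Saito and Tamura [HOST26].

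### New results

**Theorem 1.** For every $\varepsilon\in(0,1/2)$, every language in PSPACE reduces in deterministic polynomial time to instances with $|C^{\rm ini}|=|C^{\rm tar}|=M$ and $n\le M^{2+\varepsilon}$, such that

- yes-instances give $\mathrm{opt}=M$;
- no-instances give $\mathrm{opt}\le M^{\varepsilon}$.

In particular, approximation within $n^{1/2-\varepsilon}$ is PSPACE-hard.

The last assertion follows because $(1-\varepsilon)/(2+\varepsilon)>1/2-\varepsilon$.

**Theorem 2.** If $\mathrm{opt}\ge k\ge1$, there is a sequence of value at least $k^2/(2n)$ and length at most $4n^2/k$. For every fixed $c>0$, every instance with $n\ge c^{-2}$ has a polynomial-length sequence of value at least $\mathrm{opt}/(c\sqrt n)$. In particular, approximation within $c\sqrt n$ is in NP.

Together these classify all polynomial gaps, apart from one boundary line.

**Corollary 3.** For rationals $0<\beta<\alpha<1$, the promise problem of distinguishing $\mathrm{opt}\ge n^\alpha$ from $\mathrm{opt}<n^\beta$ is PSPACE-complete if $\beta>2\alpha-1$, and NP-complete if $\beta<2\alpha-1$.

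The threshold also has an unconditional form, which should be compared with Theorem 2.

**Corollary 4.** For every $\varepsilon\in(0,1/2)$ there are infinitely many instances on which every sequence of value at least $\mathrm{opt}/n^{1/2-\varepsilon}$ has length $2^{n^{\Omega(1)}}$.

### Overview of the proof

As in [FGLSS96], the vertices of our graph are accepting answers to a local test, and a clique defines partially filled tables. To reach the exponent $1/2$, a test with $2^f$ accepting answers ($f$ "free bits" [BGS98]) needs soundness about $2^{-f}$. The soundness we need is that tables which keep passing with this tiny probability cannot drift away from the codewords they represent. We never need to show that an arbitrary table is close to a codeword, because the first table is honest. This is why no PCP is needed.

There are three ingredients.

1. We encode the memory of a computation by a function that is affine along an expanding family of directions. A memory bit can be read by summing translates of this function (Section 3).
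2. We verify one such addition, in both directions, by a test with $3a+6$ free bits and soundness $O(2^{-3a})$ (Section 4). This is the main new construction. Each table stores a sum of many evaluations. The correlated evaluations needed to check the addition are hidden at two random positions of that sum.
3. We amplify the test with a disperser whose seed length and number of samples are both nearly optimal (Section 5). A constant-factor loss in either would lower the exponent.

## 2. Short sequences: proof of Theorem 2

Take a sequence of value at least $k$. Join two of its cliques if they share at least $k^2/(2n)$ vertices. Consecutive cliques are joined, so there is a shortest path $A_0,\dots,A_L$ from $C^{\rm ini}$ to $C^{\rm tar}$.

The $p=\lfloor L/2\rfloor+1$ sets $A_0,A_2,A_4,\dots$ pairwise share fewer than $k^2/(2n)$ vertices. Choose a $k$-subset of each, and let $d(v)$ count the chosen subsets containing $v$. By Cauchy–Schwarz, as in the Johnson bound,
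$$\frac{(pk)^2}{n}\le\sum_v d(v)^2\le pk+\frac{p^2k^2}{2n}.$$
Thus $p\le 2n/k$ and $L<4n/k$. Moving from $A_j$ to $A_{j+1}$ through their intersection takes at most $n$ steps. This proves the first assertion.

Now let $k=\mathrm{opt}$; the case $k=0$ is trivial. If $k\ge2\sqrt n/c$, then $k^2/(2n)\ge k/(c\sqrt n)$ and we are done. Otherwise $s=\lceil k/(c\sqrt n)\rceil$ is at most $\min(k,\lceil2/c^2\rceil)$. Choose an $s$-subset of every clique in an optimal sequence. The union of two consecutive subsets is a clique. After cutting out loops, at most $n^s$ subsets remain. Passing through their consecutive unions gives a sequence of value at least $s$ and length $O(sn^s)$. ∎

## 3. The code

Let $Z$ be a finite $\mathbb F_2$-vector space and $\mathcal V$ a list of subspaces of $Z$. A *block* is a coset $z+V$ with $V\in\mathcal V$. A *random block* has $z$ and $V$ uniform and independent. Call a function $Z\to\mathbb F_2$ *flat* if it is affine on every block. Linear functions are flat, as are sums and translates of flat functions.

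**Lemma 5.** Fix $\lambda>0$. In time $\mathrm{poly}(m)$ one can construct $Z$ and $\mathcal V$ of size $\mathrm{poly}(m)$, flat functions $f_1,\dots,f_m$, a nonzero linear function $\psi:Z\to\mathbb F_2$, and nonempty sets $S_1,\dots,S_m\subseteq Z$ of even size, such that:

(a) every nonzero linear $\chi:Z\to\mathbb F_2$ vanishes on at most a $\lambda$ fraction of the subspaces in $\mathcal V$;

(b) for all $x\in\mathbb F_2^m$, $i\in[m]$ and $z\in Z$, the function $f^x=\sum_jx_jf_j$ satisfies
$$\sum_{h\in S_i}f^x(z+h)=x_i\,\psi(z).$$

The directions come from points on a curve, and the functions are minors. Mao [Mao26] recently used this type of construction to obtain abelian Cayley high-dimensional expanders. We give a full proof because we need (b).

We use the Garcia–Stichtenoth tower [GS96] and the algorithm of [SAK+01], in the following form (see [GR20, §5.2]).

> For every prime power $\ell$ and $e\ge1$, there is a function field over $\mathbb F_{\ell^2}$ of genus at most $\ell^e$, with a rational place $P_\infty$ and a set $\mathcal P$ of $\ell^e(\ell-1)$ other rational places. A basis of the Riemann–Roch space $L(kP_\infty)$ and its values on $\mathcal P$ are computable in time $\mathrm{poly}(k,\ell^e)$.

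*Proof of Lemma 5.* Fix a power of two $\ell\ge4$ with $4/(\ell-1)\le\lambda$. Put $\mathbb F=\mathbb F_{\ell^2}$, with trace $\mathrm{Tr}:\mathbb F\to\mathbb F_2$. Let $r=\lceil\log_2m\rceil+1$, and take the least $e\ge1$ with $\ell^e\ge2r$.

By Riemann–Roch, $L(2\ell^eP_\infty)$ has dimension at least $2r+1$. Evaluation on $\mathcal P$ is injective on this space, since $2\ell^e<|\mathcal P|$. Gaussian elimination therefore gives functions $u_0,\dots,u_{2r}$ in it, and places $P_0,\dots,P_{2r}\in\mathcal P$, with $u_j(P_k)=\mathbf 1[j=k]$. Write $u(P)=(u_0(P),\dots,u_{2r}(P))^{\mathsf T}$ and define spaces of matrices
$$V_P=\mathbb F\cdot u(P)u(P)^{\mathsf T},\qquad \mathcal V=(V_P)_{P\in\mathcal P},\qquad Z=\sum_{P}V_P.$$
Note that $Z$ contains every diagonal matrix unit $E_{jj}=u(P_j)u(P_j)^{\mathsf T}$.

Let $\Lambda:Z\to\mathbb F$ be $\mathbb F$-linear. The values $\Lambda(u(P)u(P)^{\mathsf T})$ determine $\Lambda$. They are the values of a function $\sum c_{jk}u_ju_k\in L(4\ell^eP_\infty)$. Hence $\dim_{\mathbb F}Z\le4\ell^e+1=O(r)$, so $|Z|=\mathrm{poly}(m)$. Moreover, a nonzero $\Lambda$ vanishes on at most $4\ell^e\le\lambda|\mathcal P|$ of the spaces $V_P$. Every $\mathbb F_2$-linear $\chi$ equals $\mathrm{Tr}\circ\Lambda$ for some $\Lambda$, and it vanishes on $V_P$ exactly when $\Lambda$ does. This proves (a).

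Choose distinct $r$-subsets $A_1,\dots,A_m$ of $\{1,\dots,2r\}$. Writing $z[A]$ for a principal submatrix, set
$$f_i(z)=\mathrm{Tr}\det z[A_i\cup\{0\}],\qquad \psi(z)=\mathrm{Tr}\,z_{00},\qquad S_i=\Big\{\sum_{k\in B}E_{kk}:B\subseteq A_i\Big\}.$$
A determinant is affine along any line whose direction has rank at most one, so $f_i$ is flat. The function $\psi$ is nonzero because $\mathbb F E_{00}\subseteq Z$.

Let $D_kf(z)=f(z+E_{kk})+f(z)$. Summing translates over $S_i$ is the operator $\prod_{k\in A_i}D_k$. Now $D_k\det z[A]$ equals $\det z[A\setminus\{k\}]$ if $k\in A$, and $0$ otherwise. So this operator sends $f_i$ to $\psi$ and every other $f_j$ to $0$. This proves (b). ∎

## 4. The addition test

Fix an integer $a\ge8$ and put
$$W=2^{7a},\qquad\lambda=1/W,\qquad\gamma=1/64.$$
Take $Z,\mathcal V$ from Lemma 5. Let $\mathbb K=\mathbb F_{2^a}$, and fix $\omega\in\mathbb K\setminus\{0\}$ with $\omega^3\ne1$. From now on "linear" and "affine" are over $\mathbb F_2$. In this section, indices $i$ are taken modulo 3. We will use the following fact twice:
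$$\text{if }L_1,L_2,L_3\text{ are linear maps on }\mathbb K\text{ and }L_{i-1}(\omega t)+L_i(t)=0\text{ for all }i,t,\text{ then all }L_i=0.\tag{1}$$
Indeed, the hypothesis gives $L_i((1+\omega^3)t)=0$ for all $t$.

### 4.1 Definition and completeness

A test is specified by a finite set $\Sigma$ of *slots*, disjoint subsets $I,J\subseteq\Sigma$ of size $W$, an additional slot $*$, and a shift $h\in Z$. It queries two *partial* tables with values in $\mathbb F_2$: a lower table $F$ on $Z^\Sigma$, and an upper table $F^*$ on $Z^{\Sigma\cup\{*\}}$.

An *honest pair* has the form
$$H(z)=\sum_{s\in\Sigma}\varphi_s(z_s),\qquad H^*(z,z_*)=H(z)+f(z_*+h)+g(z_*),$$
where all $\varphi_s$ are flat, $\varphi_s=f$ for $s\in I$, and $\varphi_s=g$ for $s\in J$.

The test makes the following uniform, independent choices.

1. Choose $p\in I$ and $q\in J$. Call the slots in $\Sigma\setminus\{p,q\}$ *passive*.
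2. For each passive slot $s$, choose a random block $X_s$, with direction $V_s$. For $i=1,2,3$, choose points $v_{i,s},v^*_{i,s}\in X_s$ and a linear map $L_{i,s}:\mathbb K\to V_s$.
3. For $i=1,2,3$, choose a random block $Y_i$ and an affine map $y_i:\mathbb K\to Y_i$.

These choices define three *lower rows* $R_i:\mathbb K\to Z^\Sigma$ and three *upper rows* $R_i^*:\mathbb K\to Z^{\Sigma\cup\{*\}}$:

| slot | $R_i(t)$ | $R_i^*(t)$ |
|---|---|---|
| passive $s$ | $v_{i,s}+L_{i,s}(t)$ | $v^*_{i,s}+L_{i-1,s}(\omega t)+L_{i,s}(t)$ |
| $p$ | $y_i(t)+h$ | $y_{i-1}(\omega t)+h$ |
| $q$ | $y_{i+1}(\omega^{-1}t)$ | $y_{i+1}(\omega^{-1}t)$ |
| $*$ | (absent) | $y_i(t)$ |

The *answer* consists of the six functions $A_i=F\circ R_i$ and $A_i^*=F^*\circ R_i^*$. The test **accepts** if all six are everywhere defined, each $A_i$ is affine, and for each $i$,
$$A_i^*(t)+A_{i-1}(\omega t)+A_i(t)\quad\text{is constant in }t.\tag{2}$$
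There are $2^{3(a+1)+3}=2^{3a+6}$ accepting answers. They form a vector space containing all six-tuples of constant functions.

**Lemma 6.** An honest pair is always accepted.

*Proof.* Each coordinate of a row is an affine map into a block, so $A_i$ is affine. Each passive slot contributes a constant to (2), because $\varphi_s$ is affine on $X_s$. The slots $p,q$ contribute
$$f(y_{i-1}(\omega t)+h)+g(y_i(t))+f(y_i(t)+h)+g(y_{i+1}(\omega^{-1}t))$$
to $A_{i-1}(\omega t)+A_i(t)$. This is exactly the contribution of $p,q,*$ to $A_i^*(t)$. ∎

### 4.2 Each triple of rows samples well

**Lemma 7.** Let $(Q_1,Q_2,Q_3)$ be either the three lower rows or the three upper rows. The sets below are subsets of the domain of the corresponding table.

(i) If $B_1,B_2,B_3$ have density at least $\gamma$, then
$$\Pr[\,Q_i(\mathbb K)\cap B_i=\emptyset\text{ for all }i\,]\le2^{37-3a}.$$

(ii) If $B$ has density at most $\gamma$, then the probability that some $Q_i$ maps some affine hyperplane of $\mathbb K$ into $B$ is at most $2^{-3a}$.

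*Proof.* For (ii), put $B_i=B$. Let $\beta_i$ be the density of $B_i$. For upper rows, let $\beta_i(y)$ be its density conditional on $z_*=y$. For lower rows, let $\beta_i(y)=\beta_i$ for all $y\in Z$.

Let $\mathcal G$ consist of $p,q$, all the blocks, and $y_1,y_2,y_3$. Given $\mathcal G$, the passive parts of $Q_1,Q_2,Q_3$ are independent uniform affine maps $\mathbb K\to\prod_sX_s$. For upper rows this uses (1), which shows that their linear parts are a bijective image of the $L_{i,s}$. A uniform affine map takes independent uniform values at affinely independent points, and in particular at any two distinct points.

*Step 1: the slots $p,q$ have little effect.* Put $\mu_{i,t}=\Pr[Q_i(t)\in B_i\mid\mathcal G]$. We claim that
$$\mathbb E\big(\mu_{i,t}-\beta_i(y_i(t))\big)^2\le2\lambda.\tag{3}$$

Write $X_s=z_s+V_s$ with $z_s$ uniform. Complete these $z_s$ to a point $z$ using the non-passive coordinates of $Q_i(t)$. Those coordinates come from distinct maps $y_j$. Hence $z$ is uniform and independent of $p,q$ and $U=\bigoplus_{s\text{ passive}}V_s$.

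Expand $\mathbf 1_{B_i}=\sum_\chi c_\chi(-1)^\chi$ over linear functionals $\chi=(\chi_s)$. Then
$$\mu_{i,t}=\mathbb E_{u\in U}\mathbf 1_{B_i}(z+u)=\sum_{\chi|_U=0}c_\chi(-1)^{\chi(z)}.$$
The terms with $\chi_s=0$ for all $s\in\Sigma$ sum to $\beta_i(y_i(t))$. For any other $\chi$, fix $s\in\Sigma$ with $\chi_s\ne0$. The event $\chi|_U=0$ requires either $s\in\{p,q\}$ or $\chi_s|_{V_s}=0$. By Lemma 5(a), it has probability at most $1/W+\lambda=2\lambda$. Parseval's identity gives (3).

The same calculation on $Z$ shows that the average of $\beta_i(\cdot)$ over $Y_i$ has mean $\beta_i$ and variance at most $\lambda$.

Put $\eta=2^{-a}$. Call $\mathcal G$ *good* if, for all $i,t$,
$$|\mu_{i,t}-\beta_i(y_i(t))|\le\eta\qquad\text{and}\qquad\mathbb E_{y\in Y_i}\beta_i(y)\le\beta_i+\eta.$$
By Chebyshev's inequality and a union bound,
$$\Pr[\mathcal G\text{ is not good}]\le(6\cdot2^a+3)\lambda/\eta^2\le7\cdot2^{-4a}.\tag{4}$$

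*Step 2: proof of (i).* Let $N_i$ be the fraction of $t\in\mathbb K$ with $Q_i(t)\in B_i$, and let $\bar\beta_i=\mathbb E_t\,\beta_i(y_i(t))$. Pairwise independence gives $\mathrm{Var}(N_i\mid\mathcal G)\le\eta/4$. For good $\mathcal G$, therefore,
$$\Pr[N_i=0\mid\mathcal G]\le\gamma^{-2}\,\mathbb E[(N_i-\beta_i)^2\mid\mathcal G]\le\gamma^{-2}\big(\eta/4+2\eta^2+2(\bar\beta_i-\beta_i)^2\big)=:\Theta_i.$$

The nonnegative variables $\Theta_1,\Theta_2,\Theta_3$ are independent, because $\Theta_i$ depends only on $y_i$. Given $Y_i$, the values of $y_i$ are pairwise independent, so $\mathbb E(\bar\beta_i-\beta_i)^2\le\lambda+\eta/4$. Hence
$$\mathbb E\,\Theta_i\le\gamma^{-2}(3\eta/4+2\eta^2+2\lambda)\le2^{12-a}.$$
The rows are independent given $\mathcal G$. The probability in (i) is thus at most
$$\mathbb E[\Theta_1\Theta_2\Theta_3]+7\cdot2^{-4a}\le2^{37-3a}.$$

*Step 3: proof of (ii).* Fix $i$ and an affine hyperplane. Choose affinely independent points $t_1,\dots,t_a$ in it. For good $\mathcal G$, the conditional probability that all $Q_i(t_j)$ lie in $B$ is at most
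$$\mathbf 1\big[\mathbb E_{y\in Y_i}\beta_i(y)\le\gamma+\eta\big]\cdot\prod_{j=1}^a\big(\beta_i(y_i(t_j))+\eta\big).$$
Given $Y_i$, the points $y_i(t_j)$ are independent and uniform in $Y_i$. So this expression has expectation at most $(\gamma+2\eta)^a\le2^{-5a}$. There are three rows and fewer than $2^{a+1}$ affine hyperplanes. Together with (4), the total probability is at most $13\cdot2^{-4a}\le2^{-3a}$. ∎

### 4.3 Correctness passes through the test

Let $F$ be a partial table and $H$ a total table on the same domain.

- $F$ is **locked on** $H$ if, for some $\xi\in\mathbb F_2$, it is defined and equal to $H+\xi$ on at least a $1-\gamma$ fraction of the domain.
- $F$ is **compatible with** $H$ if, for some $\xi\in\mathbb F_2$, it is defined and different from $H+\xi$ on at most a $\gamma$ fraction of the domain.

If $F$ is locked on $H$, then every extension of $F$ is locked on $H$, and every restriction of $F$ is compatible with $H$.

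**Lemma 8 (transfer).** Let $(H,H^*)$ be an honest pair, and suppose the test accepts $(F,F^*)$ with probability greater than $2^{41-3a}$. If $F$ is compatible with $H$ **or** $F^*$ is compatible with $H^*$, then $F$ is locked on $H$ **and** $F^*$ is locked on $H^*$.

*Proof.* Let $E=F+H$ and $E^*=F^*+H^*$. On the compatible side, add a constant so that this error table equals $1$ on at most a $\gamma$ fraction of its domain. By Lemma 6 and linearity, the test accepts $(E,E^*)$ whenever it accepts $(F,F^*)$.

In an accepted answer all six functions are affine. A nonzero affine function equals $1$ on some affine hyperplane. By Lemma 7(ii), with probability greater than $2^{41-3a}-2^{-3a}>2^{40-3a}$, the test accepts $(E,E^*)$ and the three functions on the compatible side are zero.

In this event, the three functions on the other side are constant. If the compatible side is the lower one, this follows from (2). If it is the upper one, apply (2) and then (1) to the linear parts of the $E\circ R_i$. So all six functions are constant with probability greater than $2^{40-3a}$.

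Suppose $F$ is not locked on $H$. Then the complements of $E^{-1}(0)$ and $E^{-1}(1)$ both have density greater than $\gamma$. A row on which $E$ is constant avoids one of these two complements. By Lemma 7(i), $E$ is constant on each of the three lower rows with probability at most $8\cdot2^{37-3a}=2^{40-3a}$. This is a contradiction. The same argument applies to $F^*$. ∎

## 5. A nearly optimal disperser

**Lemma 9.** Fix integers $\kappa\ge1$ and $T\ge2$, and put $\delta=1/T$. Given a finite set $\Omega$ and an integer $M_0$, one can construct in time $\mathrm{poly}(|\Omega|,M_0)$ a list of $M\ge M_0$ tuples in $\Omega^d$, where $d=(\log_2M)/\kappa$, with the following property. For every $A\subseteq\Omega$ of density at most $\rho:=\delta2^{-\kappa}/6$, at most $M^{5\delta}$ tuples of the list lie in $A^d$.

We use Zuckerman's linear-degree extractor [Zuc07].

> For fixed $\delta,\rho\in(0,1)$ there is a constant $C$ such that, for all large $\nu$, there is a polynomial-time computable $\mathrm{Ext}:\{0,1\}^\nu\times[D]\to\{0,1\}^{\nu'}$ with $D\le C\nu$ and $\nu'\ge\delta\nu/2$. If its first argument has min-entropy at least $\delta\nu$, and its second is uniform and independent, then its output is within statistical distance $\rho$ of uniform.

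*Proof of Lemma 9.* Take $C\ge4$ to be an integer. Choose a constant $k$ so large that $K:=CT\kappa k\le2^{\delta\kappa k}$.

*Inner code.* There is a map $\mathrm{Enc}:\{0,1\}^{\kappa k}\to[K]^k$ such that, for every $B\subseteq[K]$ of density at most $2^{-\kappa}$, at most $K$ inputs map into $B^k$. Indeed, a random map fails for a given $B$ with probability at most
$$\binom{2^{\kappa k}}{K}2^{-\kappa kK}\le\frac1{K!}<2^{-K}.$$
The map has constant size and can be found by exhaustive search.

*Construction.* Choose $\nu=Tw\kappa k$, with $w$ an integer, large enough that $M:=2^\nu\ge M_0$, $M^\delta\ge T$ and $2^{\nu'}\ge|\Omega|$. We can take $\nu=O(1+\log|\Omega|+\log M_0)$. Map $\{0,1\}^{\nu'}$ onto $\Omega$ by reduction modulo $|\Omega|$.

For $\pi\in\{0,1\}^\nu$, its *pool* is the list of $wK=C\nu\ge D$ elements of $\Omega$ given by $\mathrm{Ext}(\pi,j)$, with $j$ running cyclically through $[D]$. Split the pool into $w$ groups of $K$ elements.

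We produce one tuple for each string $s\in\{0,1\}^\nu$. Split $s$ into $T$ parts $s_1,\dots,s_T$, each consisting of $w$ words of $\kappa k$ bits. Let $\pi_\tau$ be the prefix $s_1\cdots s_{\tau-1}$, padded with zeros to length $\nu$. The $j$-th word of $s_\tau$ selects, through $\mathrm{Enc}$, a sequence of $k$ elements from the $j$-th group of the pool of $\pi_\tau$. The tuple consists of all $Twk=\nu/\kappa$ selected elements.

*Analysis.* The preimage of $A$ in $\{0,1\}^{\nu'}$ has density at most $2\rho$. Call $\pi$ *exceptional* if $\mathrm{Ext}(\pi,j)$ lies in this preimage for more than a $3\rho$ fraction of $j\in[D]$. There are fewer than $2^{\delta\nu}$ exceptional strings, since otherwise the uniform distribution on them would violate the extractor property.

Suppose $\pi_\tau$ is not exceptional. Cyclic repetition at most doubles densities, so at most a $6\rho=\delta2^{-\kappa}$ fraction of its pool lies in $A$. Thus at most $\delta w$ groups have more than a $2^{-\kappa}$ fraction in $A$. The number of values of $s_\tau$ that select only elements of $A$ is therefore at most
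$$2^{\kappa k\delta w}K^w\le2^{2\delta\nu/T}.$$

For a string whose tuple lies in $A^d$, let $\tau$ be the last index with $\pi_\tau$ exceptional, or $\tau=1$ if there is none. There are $T$ choices for $\tau$, at most $2^{\delta\nu}$ for the preceding parts, $2^{\delta\nu}$ for $s_\tau$, and at most $2^{2\delta\nu}$ for the remaining parts. The total is at most $TM^{4\delta}\le M^{5\delta}$. ∎

## 6. Proof of Theorem 1

### 6.1 The source problem

For $x\in\mathbb F_2^m$, let $x^{(i)}$ be $x$ with bit $i$ flipped. A *program* has a finite set of control states and a list of instructions $(c,c',i,b)$. A *configuration* is a pair $(c,x)$. For every $x$ with $x_i=b$, the instruction $(c,c',i,b)$ joins $(c,x)$ and $(c',x^{(i)})$ by an undirected edge.

**Lemma 10.** Given a program and configurations $(c^{\rm ini},x^{\rm ini})$ and $(c^{\rm tar},x^{\rm tar})$, it is PSPACE-hard to distinguish the following cases:

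- the two configurations are connected;
- the first is connected to no configuration with control state $c^{\rm tar}$.

*Proof.* It is PSPACE-complete to decide whether two satisfying assignments $x^{\rm ini},x^{\rm tar}$ of a 3-CNF formula $\Phi$ are connected by single-bit flips through satisfying assignments [GKMP09].

The instructions $(c,c'',i,b)$ and $(c'',c',i,b+1)$, with $c''$ a fresh state, form a *check*. It can be crossed, in either direction, exactly when $x_i=b$, and crossing it leaves $x$ unchanged. Checks in parallel implement a clause. Clauses in series implement a check of $\Phi$.

For each $i$, attach a loop to $c^{\rm ini}$. It consists of a check of $\Phi$, then two parallel instructions flipping bit $i$ (one for each $b$), then another check of $\Phi$. The memories reachable at $c^{\rm ini}$ are exactly the satisfying assignments connected to $x^{\rm ini}$. Finally, join $c^{\rm ini}$ to a new state $c^{\rm tar}$ by a series of checks for $x=x^{\rm tar}$. ∎

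### 6.2 Parameters

Choose $\delta=2^{-j_0}\le\varepsilon/6$, with $j_0$ an integer. Choose $a\ge8$ so large that $\kappa:=3a-44-j_0$ is positive and $(3a+6)/\kappa\le1+\delta$. Then
$$\delta2^{-\kappa}/6\ge2^{41-3a}.\tag{5}$$
Use this $a$ in Section 4, and apply Lemma 5 with the program's memory length $m$. The numbers $\delta,a,\kappa,W$ depend only on $\varepsilon$.

### 6.3 A network of addition tests

Fix disjoint slot sets $I,J_0,J_1$, each of size $W$. We build a graph $\Gamma$ whose nodes include the control states. For each instruction $(c,c',i,b)$, add a path
$$c=u_0,\ u_1,\ \dots,\ u_L=c',\qquad L=2W|S_i|,$$
with fresh internal nodes. The graph $\Gamma$ is simple and has polynomial size.

**Slots and tests.** Each position $j$ on the path has a slot set $\Sigma_j$, starting with $\Sigma_0=I\cup J_0$. Write $S_i=\{h_1,h_2,\dots\}$, and divide the path into $|S_i|$ rounds of $2W$ edges. Round $k$ starts with slot set $I\cup J$, where $J\in\{J_0,J_1\}$. Let $J'$ be the other of these two sets.

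- The first $W$ edges add the slots of $J'$, one at a time. Each carries the addition test with distinguished sets $I,J$ and shift $h_k$.
- The next $W$ edges delete the slots of $J$, one at a time. Each carries the addition test with distinguished sets $I,J'$ and shift $h_k$.

On every edge, the smaller slot set is the lower side of the test, and $*$ is the slot being added or deleted. Since $|S_i|$ is even, $\Sigma_L=I\cup J_0$.

**Intended tables.** For $x\in\mathbb F_2^m$ and $\theta\in\mathbb F_2$, define flat functions
$$g_0=\theta\psi,\qquad g_k(z)=g_{k-1}(z)+f^x(z+h_k).$$
In round $k$, assign the function $\varphi_s=f^x$ to slots in $I$, $\varphi_s=g_{k-1}$ to slots in $J$, and $\varphi_s=g_k$ to slots in $J'$. Let
$$H_j^{x,\theta}(z)=\sum_{s\in\Sigma_j}\varphi_s(z_s).$$
Consecutive tables form an honest pair for the test between them. For deleting edges, this uses $g_{k-1}(z)=f^x(z+h_k)+g_k(z)$.

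For $z\in Z^I$ and $z'\in Z^{J_0}$, put
$$T_x(z)=\sum_{s\in I}f^x(z_s),\qquad\Delta_i(z)=\sum_{s\in I}f_i(z_s),\qquad\Psi(z')=\sum_{s\in J_0}\psi(z'_s).$$
Then $T_{x^{(i)}}=T_x+\Delta_i$, and $\Psi$ takes each value on exactly half of its domain. By Lemma 5(b),
$$H_0^{x,\theta}=T_x+\theta\Psi,\qquad H_L^{x,\theta}=T_x+(\theta+x_i)\Psi.\tag{6}$$

**Stored tables.** Each internal node $u_j$ stores a partial table on $Z^{\Sigma_j}$, which its two incident tests query directly. Each control state $c$ stores one partial table $F_c$ on $Z^I$, shared by all paths at $c$. At positions $0$ and $L$ of the path above, the tests query the derived tables
$$(z,z')\mapsto F_c(z)\qquad\text{and}\qquad(z,z')\mapsto F_{c'}(z)+\Delta_i(z)+b\Psi(z'),\tag{7}$$
respectively. Thus every query reads one stored entry, plus a known offset.

### 6.4 The graph

Every test has at most $3W$ slots. Its random choices can therefore be generated from a uniform element of a set $\Omega$ of polynomial size. By padding the randomness, we use the same $\Omega$ for all tests. Apply Lemma 9 with $\delta,\kappa$, taking $M$ large enough that $M^\delta\ge|E(\Gamma)|$.

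A vertex of the output graph consists of

- an edge $e$ of $\Gamma$;
- the index of one of the $M$ tuples in $\Omega^d$;
- an accepting answer for each of the $d$ executions of the test on $e$ specified by that tuple.

Through these answers, the vertex *claims* values for some stored entries. Discard vertices that claim two different values for one entry. Two distinct vertices are adjacent if their edges have a common endpoint and their claims do not contradict each other. The two edges may be equal.

The graph is constructible in polynomial time, and
$$n\le|E(\Gamma)|\cdot M\cdot2^{(3a+6)d}\le M^{2+2\delta}\le M^{2+\varepsilon}.$$

Suppose total stored tables at the ends of $e$ always pass its test. Reading their answers on each tuple gives a clique of size $M$, which we call an *honest clique on $e$*.

For a configuration $(c,x)$ and an edge $e$ at $c$, define an honest clique $C(c,x,e)$ by storing $T_x$ at $c$ and the following table at the other end of $e$.

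- If $e$ is the first edge of its path, store $H_1^{x,0}$.
- If $e$ is the last edge of the path of $(c_0,c,i,b)$, store $H_{L-1}^{y,\,y_i+b}$, where $y=x^{(i)}$.

By (6), (7) and Lemma 6, the test always accepts these tables. Choose arbitrary edges $e^{\rm ini}$ at $c^{\rm ini}$ and $e^{\rm tar}$ at $c^{\rm tar}$, and output
$$C^{\rm ini}=C(c^{\rm ini},x^{\rm ini},e^{\rm ini}),\qquad C^{\rm tar}=C(c^{\rm tar},x^{\rm tar},e^{\rm tar}).$$

### 6.5 Completeness

Consider honest cliques on two distinct edges that share a node and store the same table there. Their union is a clique. We can move from one to the other by adding all of the second and then removing all of the first. The size never drops below $M$.

For a fixed configuration $(c,x)$, such moves connect all the cliques $C(c,x,e)$. If $(c,c',i,b)$ is an instruction and $x_i=b$, the tables $H_j^{x,0}$ give such moves along its path. They lead from $C(c,x,\text{first edge})$ to $C(c',x^{(i)},\text{last edge})$.

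Hence $\mathrm{opt}=M$ whenever the two given configurations are connected.

### 6.6 Soundness

The claims of a clique $C$ define a partial stored table $F_u^C$ at every node $u$. Call an edge $e$ of $\Gamma$ *heavy* for $C$ if more than $M^{5\delta}$ vertices of $C$ belong to $e$. Every clique of size greater than $M^\varepsilon\ge M^{6\delta}$ has a heavy edge.

Two distinct vertices with the same edge and tuple index contradict each other. So if $e$ is heavy, more than $M^{5\delta}$ tuples consist entirely of executions on which the test of $e$ accepts the tables of $C$. By Lemma 9 and (5),
$$\text{the test on a heavy edge accepts the tables of }C\text{ with probability greater than }2^{41-3a}.\tag{8}$$

Call a configuration *$r$-reachable* if its distance from $(c^{\rm ini},x^{\rm ini})$ is at most $r$. Define *$r$-legal* tables as follows.

- At a control state $c$, they are the tables $T_x$ with $(c,x)$ $r$-reachable.
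- At an internal node $u_j$ on the path of $(c,c',i,b)$, they are the tables $H_j^{x,\theta}$ for which at least one of these conditions holds:
  - **(A)** $\theta=0$, and $(c,x)$ is $r$-reachable;
  - **(B)** $\theta=x_i+b$, and $(c',x^{(i)})$ is $r$-reachable.

**Lemma 11.** Let $e$ be heavy for $C$. Suppose that at one endpoint of $e$, the table of $C$ is compatible with an $r$-legal table. Then at both endpoints, the tables of $C$ are locked on $(r+1)$-legal tables.

*Proof.* Let $e$ lie on the path of $(c,c',i,b)$, and let the given endpoint have position $j$. There is a pair $(x,\theta)$ satisfying (A) or (B) such that the table queried at position $j$ is compatible with $H_j^{x,\theta}$. For an internal node this is the definition. For $j=0$ or $j=L$ it follows from (6) and (7), with (A) or (B) respectively.

By (8) and Lemma 8, both tables queried on $e$ are locked on the intended tables for this same pair $(x,\theta)$. This proves the conclusion at internal endpoints.

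Suppose $e$ has an endpoint at position $0$. Then for some constant $\xi$,
$$F_c^C(z)=T_x(z)+\theta\Psi(z')+\xi$$
on at least $63/64$ of all pairs $(z,z')$. The left side does not depend on $z'$, and $\Psi$ is balanced. Hence $\theta=0$, and $F_c^C$ is locked on $T_x$. Under (A), $(c,x)$ is $r$-reachable. Under (B), we get $x_i=b$, so $(c,x)$ is adjacent to the $r$-reachable configuration $(c',x^{(i)})$.

Suppose $e$ has an endpoint at position $L$. Then for some constant $\xi$,
$$F_{c'}^C(z)=T_{x^{(i)}}(z)+(\theta+x_i+b)\Psi(z')+\xi$$
on at least $63/64$ of all pairs. Hence $\theta=x_i+b$, and $F_{c'}^C$ is locked on $T_{x^{(i)}}$. Under (B), $(c',x^{(i)})$ is $r$-reachable. Under (A), we get $x_i=b$, so it is adjacent to the $r$-reachable configuration $(c,x)$. ∎

**Lemma 12.** If $C_0,\dots,C_N$ is a reconfiguration sequence of value greater than $M^\varepsilon$, then some configuration with control state $c^{\rm tar}$ is $(N+1)$-reachable.

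*Proof.* We show by induction on $t$ that, at both endpoints of every heavy edge of $C_t$, the tables of $C_t$ are locked on $(t+1)$-legal tables.

For $t=0$, the only heavy edge is $e^{\rm ini}$. The table at $c^{\rm ini}$ is a restriction of $T_{x^{\rm ini}}$, so Lemma 11 applies with $r=0$.

For the induction step, let $e'$ be any heavy edge of $C_{t+1}$, and choose a heavy edge $e$ of $C_t$. One of these two cliques contains the other, so $C=C_t\cup C_{t+1}$ is a clique. Therefore $e$ and $e'$ share an endpoint $u$.

By induction, $F_u^{C_t}$ is locked on a $(t+1)$-legal table $H$. Its extension $F_u^C$ is also locked on $H$. The restriction $F_u^{C_{t+1}}$ is therefore compatible with $H$. Lemma 11, applied to $C_{t+1}$ and $e'$, completes the step.

Finally, $e^{\rm tar}$ is heavy for $C_N$. So there is an $(N+1)$-legal table at $c^{\rm tar}$, as required. ∎

In the second case of Lemma 10, no configuration with control state $c^{\rm tar}$ is reachable. Lemma 12 then gives $\mathrm{opt}\le M^\varepsilon$. This proves Theorem 1. ∎

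## 7. Proofs of the corollaries

**Proof of Corollary 3.** Membership in PSPACE follows from Savitch's theorem.

Suppose $\beta>2\alpha-1$. Choose a rational $\mu$ with
$$\alpha-\beta<\mu<\min(\alpha,1-\alpha).$$
Choose $\varepsilon$ so small that $\alpha-\mu+\varepsilon\mu<\beta$ and $\alpha+\mu+\varepsilon\mu<1$. Take an instance from Theorem 1, where $M$ may be assumed larger than any fixed constant. Put $n=\lceil M^{1/\mu}\rceil$ and $B=\lceil n^\alpha/M\rceil$.

Replace every vertex, including those in the two given cliques, by $B$ mutually adjacent twins. This multiplies $\mathrm{opt}$ by exactly $B$. Indeed, old sequences can be simulated one twin at a time, and new sequences project to old ones. The new graph has $O(n^{\alpha+\mu+\varepsilon\mu})\le n$ vertices. Pad it to $n$ vertices with isolated vertices, which does not change $\mathrm{opt}$. Yes-instances now have $\mathrm{opt}\ge n^\alpha$. No-instances have $\mathrm{opt}=O(n^{\alpha-\mu+\varepsilon\mu})<n^\beta$.

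Suppose $\beta<2\alpha-1$. For large $n$, Theorem 2 gives every yes-instance a polynomial-length sequence of value at least $n^{2\alpha-1}/2\ge n^\beta$. So the problem is in NP.

NP-hardness follows from known results. For every $\varepsilon>0$, it is NP-hard to distinguish $n_0$-vertex graphs with clique number at least $n_0^{1-\varepsilon}$ from those with clique number at most $n_0^\varepsilon$ [Hås99, Zuc07]. As in [IDH+11], add two $n_0$-cliques, completely joined to the original graph and with no edges between them. Use them as the endpoints. Then $n=3n_0$, and $\mathrm{opt}$ equals the original clique number. ∎

**Proof of Corollary 4.** There are 3-CNF formulas on $m$ variables with two satisfying assignments that are connected, but at distance $2^{m^{\Omega(1)}}$ [GKMP09]. Apply the reduction of Section 6 to them. The resulting instances have $n=\mathrm{poly}(m)$ and $\mathrm{opt}=M$. A sequence of value at least $M/n^{1/2-\varepsilon}$ has value greater than $M^\varepsilon$. By Lemma 12, its length is at least the distance between the two assignments, minus one. This is $2^{n^{\Omega(1)}}$. ∎

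Our results leave open the factors of the form $n^{1/2-o(1)}$ that are $o(\sqrt n)$, and the boundary line $\beta=2\alpha-1$ in Corollary 3.
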